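\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{define}[theorem]{Definition}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\gl}{{\cal G}}
\newcommand{\mon}[1]{\langle #1 \rangle^{+}}

\begin{document}

\title{Infinitely many hyperbolic $3$-manifold groups\\
with no faithful action on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article is about the existence of actions of $3$-manifold groups on
the circle. We prove that there are infinitely many closed hyperbolic
$3$-manifolds for which every action of the fundamental group on the circle,
by homeomorphisms, factors through a finite group. Calegari and Dunfield
\cite{Ca-Du} asked which atoroidal $3$-manifolds have faithful circle actions,
and they found one hyperbolic manifold which does not, the Weeks manifold.
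Their work left open whether there are infinitely many. As far as we know, the
Weeks manifold has remained the only hyperbolic example in the literature,
see the discussion in \cite{Ba-Cl}.

Circle actions are a common consequence of many of the structures studied on a
closed orientable hyperbolic $3$-manifold. The fundamental group acts
faithfully on the circle if the manifold has a taut foliation, a pseudo-Anosov
flow or a tight essential lamination with solid torus guts. These are theorems
of Thurston and of Calegari and Dunfield \cite{Ca-Du}. The same is true if
there is a quasigeodesic flow \cite{Ca}. It is also true if the group is left
orderable, in particular if the first Betti number is positive \cite{BRW}.
Hence by Agol's theorem \cite{Ag} some finite index subgroup always acts
faithfully. Boyer, Gordon and Hu \cite{BGH} have shown how to obtain many
different circle actions from a single flow.

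Much less is known in the negative direction. For actions on the line there
are many infinite families of examples, beginning with those of Roberts,
Shareshian and Stein \cite{RSS}, see also \cite{DPT,Ro-Sh,BGW,Li-Wa}. For
actions on trees there is the infinite family of Fenley \cite{Fe}. The circle
is harder for the following reason. Extending an argument of \cite{Ca-Du},
Ba and Clay \cite{Ba-Cl} proved that the group of a closed hyperbolic
$3$-manifold is circularly orderable, that is, it embeds in
${\rm Homeo}_+(S^1)$, if and only if some finite cyclic cover has left
orderable group. So all cyclic covers have to be excluded at once. For the Weeks
manifold these have degree $1$ or $5$ and can be examined one at a time.
In a sequence of Dehn fillings such as those of \cite{Fe}, the degrees
and the volumes of the covers tend to infinity with the filling slope.

Here are our examples. Let $M$ be the bundle over the circle whose fiber is a
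torus with one boundary component, and whose monodromy is the product of the
cubes of two Dehn twists of the same sign, along curves meeting once. On
homology the monodromy is
$$ A \ = \ \left[ \begin{array}{rr} 1 & -3 \\ 3 & -8 \end{array} \right]. $$
Let $\gamma$ be the boundary of the fiber and let $\tau$ be the curve in
$\partial M$ traced by a point of $\gamma$. Orientations are fixed in section
\ref{group}. Let $M_{p/q}$ be the Dehn filling of $M$ which kills
$\tau^p \gamma^q$.

\vskip .15in
\noindent
{\bf Main Theorem:} \ Suppose that $p = 3^k$ with $k \geq 1$ and that
$|p - 2q| = 1$. Then every homomorphism from $\pi_1(M_{p/q})$ to
${\rm Homeo}(S^1)$ has finite cyclic image.
\vskip .15in

The trace of $A$ is $-7$, so the interior of $M$ is hyperbolic of finite volume
\cite{Th2}. Consequently $M_{p/q}$ is hyperbolic with finitely many exceptions
\cite{Th1}. Its first homology group is $\Z_3 \oplus \Z_3 \oplus \Z_p$, so
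different values of $k$ give different manifolds. We obtain:

\vskip .15in
\noindent
{\bf Corollary:} \ There are infinitely many closed orientable hyperbolic
$3$-manifolds whose fundamental groups have no faithful action on the circle.
In particular these groups are not circularly orderable.
\vskip .15in

The volumes of these manifolds are less than the volume of $M$ \cite{Th1}, and
there are only finitely many arithmetic hyperbolic $3$-manifolds of bounded
volume \cite{Bo}. So almost all of the examples are non arithmetic, in
contrast with the Weeks manifold.

The method comes from Fenley's proof that there are laminar free hyperbolic
manifolds \cite{Fe}, which builds on \cite{RSS}. He considers fillings with
$|p-2q| = 1$ of another family of punctured torus bundles. He rules out actions
on trees, with no invariant metric, by evaluating short relations at suitable
points. The filling enters in his crucial case B.2 as follows. When
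$|p-2q|=1$ the degeneracy curve $\delta = \tau^2\gamma$ generates the image of
the peripheral group, so whatever is invariant under $\delta$ is invariant
under $\tau$. In \cite{Fe} this is applied to a prong of a tree. We apply it
to a monoid of positive words in the fiber group. The conclusion is that
certain pairs of elements generate the fiber group as a monoid, so they cannot
both push a finite collection of rays into itself.

A circle action will be converted into an action on a finite union of oriented
lines, which the group permutes cyclically (definition \ref{lines}). The Main
Theorem is then a consequence of:

\vskip .15in
\noindent
{\bf Theorem L:} \ Suppose that $p \geq 3$, that $|p-2q| = 1$ and that
$n \geq 1$ is a power of $3$. Then every action of $\pi_1(M_{p/q})$ on $n$
lines has a finite orbit.
\vskip .15in

Two choices make the proof independent of $n$. The monodromy is chosen so that
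the torsion of $H_1(M)$ has exponent $3$. Hence the fiber group moves a given
line to at most three positions. The filling is chosen so that $n$ is a power
of $3$. The subgroups of a cyclic $3$-group are nested, so if the fiber group
moves the lines at all, then either $n = 3$ or $\tau$ alone permutes the
lines transitively. In the second case, information about one line is carried
by $\tau$ to all the others. The proof is elementary and uses no machine
computation.

\section{The group}
\label{group}

Let $\alpha, \beta$ be a basis of the free fundamental group of the fiber, with
basepoint in the boundary, so that the boundary curve is
$$\gamma \ = \ \alpha \beta \alpha^{-1} \beta^{-1}.$$
The automorphisms $s: (\alpha,\beta) \mapsto (\alpha\beta^3, \beta)$ and
$t: (\alpha,\beta) \mapsto (\alpha, \beta\alpha^{-3})$ fix $\gamma$. They are
induced by cubes of Dehn twists supported away from the boundary. The monodromy
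of $M$ induces $\phi = s \circ t$, that is,
$$\phi(\alpha) \ = \ \alpha\beta^3, \qquad
\phi(\beta) \ = \ \beta(\alpha\beta^3)^{-3}.$$
Orient $\tau$ so that $\tau^{-1} g \tau = \phi(g)$ for $g$ in the group of the
fiber. In the presence of $\tau^{-1}\alpha\tau = \phi(\alpha)$, the relation
$\tau^{-1}\beta\tau = \phi(\beta)$ is equivalent to
$\tau\beta\tau^{-1} = \beta\alpha^3$. So $\gl = \pi_1(M_{p/q})$ has generators
$\alpha, \beta, \tau$ and relations
\begin{equation}
\tau^{-1}\alpha\tau \ = \ \alpha\beta^3, \qquad
\tau\beta\tau^{-1} \ = \ \beta\alpha^3, \qquad
\tau^p\gamma^q \ = \ 1.
\label{rel}
\end{equation}
Its abelianization is $\Z_3 \oplus \Z_3 \oplus \Z_p$, with $\alpha, \beta$
generating the first two factors.

Until section \ref{remarks} we assume that $p \geq 3$ and $|p - 2q| = 1$.
Notice that $0 < q < p$. We will need to change generators.

\begin{define}
A frame is a generating triple $(\alpha,\beta,\tau)$ of $\gl$ which satisfies
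(\ref{rel}), with $\gamma = \alpha\beta\alpha^{-1}\beta^{-1}$ and with $q$
equal to one of the two numbers $(p \pm 1)/2$.
\end{define}

The following notation and formulas apply to any frame. The first two relations
show that $\tau$ commutes with $\gamma$ and that the {\em fiber group}
$F = \langle \alpha, \beta \rangle$ is normal in $\gl$. It has finite index,
because $\tau^p$ is in $F$. Put
$$\delta \ = \ \tau^2\gamma, \qquad \epsilon \ = \ 2q - p \ = \ \pm 1, \qquad
\kappa \ = \ \delta^{\epsilon}, \qquad \eta \ = \ (\tau\gamma)^{-1}.$$
The third relation gives $\delta^q = \tau^{\epsilon}$ and
$\delta^p = \gamma^{-\epsilon}$. Therefore
\begin{equation}
\tau \ = \ \kappa^q, \qquad \eta \ = \ \kappa^{p-q}, \qquad
\gamma^{-1} \ = \ \kappa^p,
\label{powers}
\end{equation}
and the three exponents are positive. From the definition of $\gamma$,
\begin{equation}
e\beta \ = \ \gamma\beta e \qquad \mbox{whenever } e = \alpha\beta^j, \ j \in \Z.
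\label{comm}
\end{equation}
Two elements of this form will be used constantly:
$$u \ = \ \alpha\beta, \qquad v \ = \ \alpha\beta^2.$$

\begin{lemma}
The following hold in $\gl$:
\begin{gather}
\tau^{-1}\beta\tau \ = \ (v\beta v\beta v)^{-1}, \qquad
\tau^{-1}u\tau \ = \ \gamma\,(v\beta v)^{-1}, \label{neg} \\
\eta u\eta^{-1} \ = \ v^{-3}u, \qquad
\eta^{-1}v\eta \ = \ vu^{-3}, \qquad
\gamma \ = \ vu^{-1}v^{-1}u. \label{mirror}
\end{gather}
\end{lemma}

\begin{proof}
Let $w = \tau^{-1}\alpha\tau = \alpha\beta^3 = v\beta$. Then
$\tau^{-1}\beta\tau = \beta w^{-3}$, and by (\ref{comm})
$$\tau^{-1}u\tau \ = \ w\beta w^{-3} \ = \ \gamma\beta w^{-2}.$$
As $\beta w^{-1} = v^{-1}$, these are the two formulas (\ref{neg}). The last
formula in (\ref{mirror}) follows from $vu^{-1} = \alpha\beta\alpha^{-1}$ and
$v^{-1}u = \beta^{-1}$. Next use $\gamma = w\beta w^{-1}\beta^{-1}$ to get
$$\eta u\eta^{-1} \ = \ \gamma^{-1}(\tau^{-1}u\tau)\gamma \ = \
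\beta w^{-2}\gamma \ = \ (\beta w^{-1})^2\beta^{-1} \ = \ v^{-3}u.$$
Finally $v = w\beta^{-1}$, so
$\tau v\tau^{-1} = \alpha(\beta\alpha^3)^{-1} = \alpha^{-2}\beta^{-1}$. Since
$\beta^{-1}\gamma^{-1} = \alpha\beta^{-1}\alpha^{-1}$,
$$\eta^{-1}v\eta \ = \ \gamma\alpha^{-2}\beta^{-1}\gamma^{-1} \ = \
\gamma\alpha^{-1}\beta^{-1}\alpha^{-1} \ = \
(\alpha\beta\alpha^{-1})\,u^{-2} \ = \ vu^{-3}. \qedhere$$
\end{proof}

We record the first formula in (\ref{mirror}) in the form
\begin{equation}
v^3 \ = \ u\eta u^{-1}\eta^{-1}.
\label{cube}
\end{equation}

\begin{lemma}
If $(\alpha,\beta,\tau)$ is a frame, then so are $(\beta,\alpha,\tau^{-1})$ and
$(v,u^{-1},\eta)$, with the same fiber group. Given a homomorphism $\chi$ from
$\gl$ to a cyclic group, there is a frame with $\chi(\beta) = 0$.
\label{frames}
\end{lemma}

\begin{proof}
The first change exchanges the first two relations in (\ref{rel}) and inverts
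both $\tau$ and $\gamma$. For the second change, notice that $u, v$ generate $F$
and that (\ref{mirror}) can be written
$$\eta^{-1}v\eta \ = \ v(u^{-1})^3, \qquad \eta u^{-1}\eta^{-1} \ = \ u^{-1}v^3,$$
the commutator of $v$ and $u^{-1}$ being $\gamma$. Also
$\eta^p\gamma^{p-q} = \tau^{-p}\gamma^{-q} = 1$. So this is a frame, with $p-q$
in place of $q$.

The elements $\chi(\alpha), \chi(\beta)$ have order dividing $3$, so they lie in
a common subgroup of order $1$ or $3$. Hence $\chi$ vanishes on one of
$\beta, \alpha, u^{-1}, v$. Each of these is the second entry of a frame. For
$v$ use the second change and then the first.
\end{proof}

\noindent
{\bf Notation:} \ As in \cite{Fe}, actions are on the right. The image of $x$
under $g$ is $xg$, and $xgh = (xg)h$.

\section{Outline of the proof}

\begin{define}
An action of $\gl$ on $n$ lines consists of a surjective homomorphism
$\chi: \gl \rightarrow \Z_n$ and an action of $\gl$ on $L = \R \times \Z_n$, in
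which every $g$ takes each line $\R \times \{ i \}$ onto
$\R \times \{ i + \chi(g) \}$ by an increasing homeomorphism.
\label{lines}
\end{define}

Inequalities between points of $L$ always refer to points in the same line.
They are preserved by $\gl$. If $\chi(g) = 0$, we say that $g$ moves $x$
{\em up} when $xg > x$ and {\em down} when $xg < x$. Notice that
$\chi(\gamma) = 0$. We are free to reverse the orientations of all the lines
simultaneously.

In section \ref{prel} we deduce the Main Theorem from Theorem L. To prove
Theorem L we suppose that there is an action without finite orbits, and choose
a frame with $\chi(\beta) = 0$. There are four cases. In the last three
$\chi(\alpha) \neq 0$.

\begin{itemize}
\item Case R $-$ the fiber group preserves each line.
\item Case A $-$ $\gamma$ acts freely.
\item Case B $-$ $\gamma$ has a fixed point, $\tau$ moves the lines.
\item Case C $-$ $\gamma$ has a fixed point, $\tau$ preserves each line.
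\end{itemize}

The main tool is the statement about monoids, lemma \ref{monoid}. It settles
case R at once. When $\chi(\alpha) \neq 0$ it implies that $\beta$ moves points
in both directions among any three consecutive points of an orbit of $u$ or
$v$. From this we get a restriction on the position of the fixed points of
$\gamma$, lemma \ref{gap}.

Case B is the main one for covers of large degree. Here $\tau$ produces one
fixed point of $\gamma$ in each line. Lemma \ref{gap} forces $\alpha$ and $u$ to
move this whole configuration in the same direction, which lemma \ref{monoid}
does not allow. Case C concerns only three lines. There we find one point which
$\kappa$ moves up according to one relation, and down according to another.

\section{Preliminaries}
\label{prel}

\noindent
{\bf From the circle to lines}
\vskip .08in

The next lemma is an explicit version, for our group, of the passage to a cyclic
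cover used in \cite{Ca-Du,Ba-Cl}.

\begin{lemma}
Theorem L implies the Main Theorem.
\label{reduce}
\end{lemma}

\begin{proof}
Let $p = 3^k$ and let $\gl$ act on $S^1 = \R/\Z$. The action preserves
orientation, since the abelianization of $\gl$ has odd order. Let $T$ be the unit
translation of $\R$ and $H$ the group of increasing homeomorphisms commuting
with $T$. Choose lifts $a, b, d$ in $H$ of the homeomorphisms given by
$\alpha, \beta, \tau$. By (\ref{rel}) there are integers $i,j,l$ with
$$d^{-1}ad \ = \ ab^3T^i, \qquad dbd^{-1} \ = \ ba^3T^j, \qquad
d^p(aba^{-1}b^{-1})^q \ = \ T^l.$$
Let $X$ be the quotient of $\R \times \Z$ by the identifications
$(y, m+p) \sim (y+1, m)$. It is a disjoint union of $p$ oriented lines, indexed
by $m$ modulo $p$. The group $H$ acts on $X$ through the first coordinate. The
map $\sigma: (y,m) \mapsto (y,m+1)$ commutes with $H$, and $\sigma^p = T$.
It follows that
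$$a\,\sigma^{jp/3}, \qquad b\,\sigma^{ip/3}, \qquad d\,\sigma^{-l}$$
satisfy the relations (\ref{rel}). This defines an action of $\gl$ on $X$, where
each $g$ acts as the product of a power of $\sigma$ and a lift of its action on
$S^1$. The lines are permuted through a homomorphism $\gl \rightarrow \Z_p$.
Let $K$ be its kernel. Then $\gl/K$ is cyclic and its order $n$ is a power of
$3$. Elements of $K$ act on the line $\R \times \{ 0 \}$ by lifts of their
actions on $S^1$.

If $K$ fixes this line pointwise, then the action on $S^1$ factors through
$\gl/K$ and we are done. Otherwise let $I$ be a component of the complement, in
this line, of the set of points fixed by all of $K$. It is an open interval
invariant under $K$. It has $n$ translates under $\gl$, which lie in different
lines. Identifying each of them with $\R$ we get an action on $n$ lines. By
Theorem L it has a finite orbit. This orbit meets $I$ in a finite nonempty set
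invariant under $K$. As $K$ preserves the order, it fixes each point of this
set. This contradicts the choice of $I$.
\end{proof}

\noindent
{\bf Positive words}
\vskip .08in

Given $g,h$ in $\gl$, let $\mon{g,h}$ be the monoid they generate, that is, the
set of products of $g$'s and $h$'s with no inverses allowed.

\begin{lemma}
For any frame, each of the monoids
$$\mon{\alpha,u}, \qquad \mon{\beta^{\pm 1}, u^{\pm 1}}, \qquad
\mon{\beta^{\pm 1}, v^{\pm 1}}$$
is equal to $F$. The signs may be chosen independently.
\label{monoid}
\end{lemma}

\begin{proof}
We begin with $S = \mon{\beta,v}$, and show first that
$\delta^{-1}S\delta \subset S$. Write $g^* = \tau^{-1}g^{-1}\tau$. Then
$(gh)^* = h^*g^*$, \ $\gamma^* = \gamma^{-1}$ and
$\delta^{-1}g\delta = \gamma^{-1}g^{**}\gamma$. Consider the positive words
$$B \ = \ v\beta v\beta v, \qquad W \ = \ B\,v\beta v.$$
Since $v = u\beta$, the formulas (\ref{neg}) give
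$$\beta^* \ = \ B, \qquad v^* \ = \ W\gamma^{-1}.$$
Let $Y$ be a positive word in $\beta, v$ with first letter $v$. Then $Y^*$ is a
product of blocks $B$ and $W\gamma^{-1}$, and the last block is $W\gamma^{-1}$.
Every block starts with $v\beta$, and $\gamma^{-1}v\beta = \beta v$ by
(\ref{comm}). So a letter $\gamma^{-1}$ placed in front of a block is absorbed by
the first two letters of that block. It follows that both $Y^*\gamma$ and
$\gamma^{-1}Y^*\gamma$ are in $S$. Taking $Y = B$ and $Y = W$ we obtain
$$\delta^{-1}\beta\delta \ = \ \gamma^{-1}B^*\gamma \ \in \ S, \qquad
\delta^{-1}v\delta \ = \ \gamma^{-1}(W\gamma^{-1})^*\gamma \ = \ W^*\gamma
\ \in \ S.$$

Therefore the monoids $S_j = \delta^jS\delta^{-j}$, $j \in \Z$, increase with
$j$. Their union $S_{\infty}$ is a monoid contained in $F$ and invariant under
conjugation by $\delta^{\pm 1}$. By (\ref{powers}), $\tau$ is a power of
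$\delta$. This is the essential use of the condition $|p-2q| = 1$. Hence
$S_{\infty}$ contains $\tau^{-1}\beta\tau = B^{-1}$, and so it contains
$$v^{-1} \ = \ B^{-1}\,v\beta v\beta \qquad \mbox{and} \qquad
\beta^{-1} \ = \ v\,B^{-1}\,v\beta v.$$
So some $S_j$ contains all of $\beta^{\pm 1}, v^{\pm 1}$, and is equal to $F$.
As $F$ is normal, $S = F$.

Now apply this conclusion to the frame $(\beta,\alpha,\tau^{-1})$. It says that
$\mon{\alpha,\beta\alpha^2} = F$. Conjugating by $\alpha$ gives
$\mon{\alpha, u\alpha} = F$, hence $\mon{\alpha,u} = F$. The equalities
$\alpha = u\beta^{-1}$, $u = v\beta^{-1}$ and $v = u\beta$ show that
$$\mon{\alpha,u} \ \subset \ \mon{\beta^{-1},u} \ \subset \ \mon{\beta^{-1},v},
\qquad \mon{\beta,v} \ \subset \ \mon{\beta,u}.$$
So all of these are equal to $F$. The remaining four monoids are obtained by
taking inverses.
\end{proof}

\noindent
{\bf Actions without finite orbits}
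\vskip .08in

From here to the end of section \ref{casec} we suppose that Theorem L fails. Fix
an action on $n$ lines without finite orbits, with $n$ a power of $3$. By lemma
\ref{frames} we can fix a frame with $\chi(\beta) = 0$.

A {\em configuration} is a nonempty subset $O$ of $L$ with at most one point in
each line. Let $O^+$ be the union of the rays $[x, +\infty)$ for $x$ in $O$.

\begin{lemma}
If $O$ is a configuration and $\mon{g,h} = F$, then $g$ and $h$ cannot both map
$O^+$ into itself.
\label{rays}
\end{lemma}

\begin{proof}
Otherwise every element of $F$ maps $O^+$ into itself. So does its inverse, hence
$F$ leaves invariant $O^+$ and its boundary $O$. Since $F$ has finite index, the
points of $O$ have finite orbits under $\gl$.
\end{proof}

If $\chi(\alpha) \neq 0$, then $\chi(\alpha) = \chi(u) = \chi(v)$ has order $3$.
The next three lemmas concern this situation. The first is the only place where
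we use that $n$ is a power of $3$.

\begin{lemma}
Suppose $\chi(\alpha) \neq 0$. If $\chi(\tau) \neq 0$, then $\tau$ permutes the
lines transitively. If $\chi(\tau) = 0$, then $n = 3$ and $\chi(\kappa) = 0$.
\label{nested}
\end{lemma}

\begin{proof}
The group $\Z_n$ is generated by $\chi(\alpha)$ and $\chi(\tau)$. Every nonzero
subgroup of $\Z_n$ contains the subgroup of order $3$, so contains
$\chi(\alpha)$. This proves the first assertion. If $\chi(\tau) = 0$, then
$\chi(\alpha)$ generates $\Z_n$, and $\chi$ vanishes on
$\kappa = (\tau^2\gamma)^{\epsilon}$.
\end{proof}

\begin{lemma}
Suppose $\chi(\alpha) \neq 0$. Let $y$ be in $L$ and let $e$ be $u$ or $v$. Then
$\beta$ moves at least one of the points $y, ye, ye^2$ down, and at least one of
them up.
\label{three}
\end{lemma}

\begin{proof}
The three points lie in different lines, so they form a configuration $O$.
The point $ye^3$ is in the same line as $y$. If $ye^3 \geq y$, then $e$ maps
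$O^+$ into itself. If $ye^3 \leq y$, then $e^{-1}$ does. By lemmas \ref{monoid}
and \ref{rays}, neither $\beta$ nor $\beta^{-1}$ maps $O^+$ into itself. This is
the assertion.
\end{proof}

It is convenient to introduce the sets
$$D \ = \ \{ y \in L \ | \ y\beta \geq y \}, \qquad
D' \ = \ \{ y \in L \ | \ y\gamma\beta \geq y \}.$$
Lemma \ref{three} says in particular that $y, ye, ye^2$ are never all in $D$.
These sets have the following properties.

\begin{itemize}
\item[(i)] For any $j$, the point $y\alpha\beta^j$ is in $D$ if and only if $y$
is in $D'$. This follows from (\ref{comm}).
\item[(ii)] If $y \leq z \leq y\beta$ then $z$ is in $D$, because
$z\beta \geq y\beta \geq z$. In the same way, if $y \leq z \leq y\gamma\beta$
then $z$ is in $D'$.
\item[(iii)] A fixed point of $\gamma$ is in $D$ if and only if it is in $D'$.
\end{itemize}

\begin{lemma}
Suppose $\chi(\alpha) \neq 0$ and let $x$ be a fixed point of $\gamma$. Then
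$\gamma$ has no fixed point in the closed interval (possibly degenerate) with
endpoints $x\alpha$ and $x\alpha\beta^3$. This interval contains $xu$ and $xv$.
\label{gap}
\end{lemma}

\begin{proof}
Reversing orientations if needed, assume that $x$ is in $D$. By (iii) and (i),
all the points $x\alpha\beta^j$ are in $D$. Hence
$$x\alpha \ \leq \ xu \ \leq \ xv \ \leq \ x\alpha\beta^3.$$
Suppose that $z\gamma = z$ and
$x\alpha\beta^j \leq z \leq x\alpha\beta^{j+1}$, where $j$ is $0, 1$ or $2$. By
(ii) and (iii), $z$ is in both $D$ and $D'$.

Suppose first that $j = 0$. Then $z \leq xu$, and $x\alpha \leq z$ gives
$xu \leq z\beta = z\gamma\beta$. By (ii) the point $xu$ is in $D'$, so by (i)
the point $xu^2$ is in $D$. Then $x, xu, xu^2$ are all in $D$, contradicting
lemma \ref{three}.

Suppose now that $j$ is $1$ or $2$, so $e = \alpha\beta^j$ is $u$ or $v$. Apply
$e^{-1}$ to $xe \leq z \leq xe\beta$ and use (\ref{comm}):
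$$x \ \leq \ ze^{-1} \ \leq \ x\gamma\beta \ = \ x\beta.$$
By (ii) the point $ze^{-1}$ is in $D$. By (i) so is $ze$. Then $ze^{-1}, z, ze$
are all in $D$, again contradicting lemma \ref{three}.
\end{proof}

\section{Case R $-$ the fiber group preserves each line}

Here $\chi(\alpha) = 0$. This case amounts to the non orderability of a filling
of a once punctured torus bundle, which is known \cite{Ro-Sh,Li-Wa}. It also
follows directly from the lemmas above.

Let $y$ be any point of $L$. One of $\beta^{\pm 1}$ maps the ray $[y,+\infty)$
into itself, and so does one of $v^{\pm 1}$. By lemma \ref{monoid} these two
elements generate $F$ as a monoid. This contradicts lemma \ref{rays} for the
configuration $\{ y \}$.

From now on $\chi(\alpha) \neq 0$.

\section{Case A $-$ $\gamma$ acts freely}

In each line, $\gamma$ either moves all points up or moves all points down.

\vskip .1in
\noindent
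{\bf Case A.1} $-$ The direction is the same in all lines.

We may assume that it is up. If $y$ is in $D$, then
$y\gamma\beta > y\beta \geq y$. So $y$ is in $D'$, and by (i) the point $yu$ is
in $D$. Hence for any $y$ in $D$ the points $y, yu, yu^2$ are all in $D$. Lemma
\ref{three} forbids this, and it also shows that $D$ is not empty. This is a
contradiction.

\vskip .1in
\noindent
{\bf Case A.2} $-$ Both directions occur.

Since $\tau$ commutes with $\gamma$, it cannot permute the lines transitively. By
lemma \ref{nested} there are three lines and $\kappa$ preserves each of them. By
(\ref{powers}), $\eta$ moves each point in the direction opposite to $\gamma$.

The element $u$ permutes the three lines cyclically. So there is a line $l$ such
that $\eta$ moves the points of $l$ down and the points of $lu$ up. For $y$ in
$l$ we have $yu\eta u^{-1} > y$, and (\ref{cube}) gives
$$yv^3 \ = \ (yu\eta u^{-1})\eta^{-1} \ > \ y\eta^{-1} \ > \ y.$$
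So $v^3$ moves all points of $l$ up. As $v$ commutes with $v^3$ and permutes the
lines transitively, $v^3$ moves all points of $L$ up.

There is also a line $l'$ such that $\eta$ moves the points of $l'$ up and the
points of $l'u$ down. The same computation shows that $v^3$ moves the points of
$l'$ down. This contradiction rules out case A.

\section{Case B $-$ $\gamma$ has a fixed point, $\tau$ moves the lines}

Here $\chi(\tau) \neq 0$, so by lemma \ref{nested} $\tau$ permutes the lines
transitively. Let $O$ be the orbit of a fixed point of $\gamma$ under the powers
of $\tau$. All points of $O$ are fixed by $\gamma$, and $O$ is finite because
$\tau^p = \gamma^{-q}$. A power of $\tau$ which preserves a line permutes the
finitely many points of $O$ in that line preserving their order, so it fixes
them. It follows that $O$ has exactly one point in each line.

For $x$ in $O$, let $x'$ be the point of $O$ in the line of $x\alpha$. By lemma
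\ref{gap} the points
$$x\alpha, \qquad xu, \qquad x\alpha\beta^3$$
are either all above $x'$ or all below $x'$. Call $x$ {\em high} in the first
case and {\em low} in the second.

The points $x\tau\alpha$ and $x\alpha\tau$ are in the same line, so
$(x\tau)' = x'\tau$. The first relation in (\ref{rel}) gives
$(x\tau)\alpha\beta^3 = (x\alpha)\tau$. Therefore
$$x\alpha \ > \ x' \qquad \Longleftrightarrow \qquad
(x\tau)\alpha\beta^3 \ > \ (x\tau)'.$$
In other words, $x$ is high if and only if $x\tau$ is high. Since $O$ is a single
orbit of $\tau$, its points are all high or all low. Reversing orientations if
needed, we may assume they are all high. Then both $\alpha$ and $u$ map $O^+$
into itself. But $\mon{\alpha,u} = F$ by lemma \ref{monoid}, so this contradicts
lemma \ref{rays}. Case B cannot occur.

\section{Case C $-$ $\gamma$ has a fixed point, $\tau$ preserves each line}
\label{casec}

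By lemma \ref{nested}, $\kappa$ preserves each line. By (\ref{powers}) the
elements $\kappa, \tau, \eta$ and $\gamma^{-1}$ have the same fixed points, and
they move any other point in the same direction. Call a point {\em rising} if
they move it up.

Let $o$ be a fixed point of these elements and let $x_j = o\alpha\beta^j$. Then
$$x_1 \ = \ ou, \qquad x_2 \ = \ ov, \qquad
x_3 \ = \ o\tau^{-1}\alpha\tau \ = \ x_0\tau.$$
By lemma \ref{gap} the point $x_0$ is not fixed by $\gamma$, hence not by $\tau$.
So $x_3 \neq x_0$, and after reversing orientations if needed,
$$x_0 \ < \ x_1 \ < \ x_2 \ < \ x_3.$$
Since $x_3 = x_0\tau$, every point of $[x_0,x_3]$ is rising. We determine in two
ways the direction in which the point
$$y \ = \ ovu \ = \ x_2u$$
is moved.

\vskip .1in
\noindent
{\bf Claim 1} $-$ The point $y$ is rising.

The point $ou = x_1$ is rising, so $ou\eta u^{-1} > o$. By (\ref{cube}),
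$ov^3 > o\eta^{-1} = o$. Applying $v$ we get $x_2v^3 > x_2$. Now use
(\ref{cube}) again, together with the fact that $x_2$ is rising:
$$x_2u\eta u^{-1} \ = \ x_2v^3\eta \ > \ x_2\eta \ > \ x_2.$$
Applying $u$ gives $y\eta > y$.

\vskip .1in
\noindent
{\bf Claim 2} $-$ The point $y$ is moved down by $\tau$.

Let $g = \gamma\beta = \alpha\beta\alpha^{-1}$. Then $g$ preserves each line and
$\alpha\beta^j = g^j\alpha$ for all $j$. In particular $y = x_2g\alpha$. Since
$x_0$ is rising,
$$x_3\gamma \ = \ x_0\tau\gamma \ = \ x_0\eta^{-1} \ < \ x_0.$$
Apply $\beta$ to get $x_3g < x_1$. Hence
\begin{equation}
x_2g \ < \ x_3g \ < \ x_2 \ < \ x_2\eta.
\label{chain}
\end{equation}
Let $z = x_2\eta\alpha$. By (\ref{chain}), $y < z$. Using
$\alpha\tau = \tau\alpha\beta^3 = \tau g^3\alpha$, \ $\eta\tau = \gamma^{-1}$ and
$\gamma^{-1}g = \beta$, we compute
$$z\tau \ = \ x_2\eta\tau g^3\alpha \ = \ x_2\beta g^2\alpha \ = \
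(x_3g)\,g\alpha \ < \ x_2\,g\alpha \ = \ y,$$
where the inequality comes from (\ref{chain}). Therefore $y\tau < z\tau < y$.

\vskip .1in
The two claims are incompatible, so case C cannot occur. All cases have been
excluded. This proves Theorem L, and by lemma \ref{reduce} the Main Theorem.

\section{Remarks}
\label{remarks}

The condition $|p-2q| = 1$ in the Main Theorem cannot be weakened. Since the
eigenvalues of $A$ are negative, the degeneracy locus of the suspension flow in
$M$ is a single curve $\tau^2\gamma^m$ with $m$ odd. If $|mp - 2q| \geq 2$, the
flow induces a pseudo-Anosov flow in $M_{p/q}$ \cite{Fr}. If in addition
$M_{p/q}$ is hyperbolic, then its group acts faithfully on the circle
\cite{Ca-Du}. Comparing with the Main Theorem for large $k$ confirms that
$m = 1$, that is, the degeneracy locus is $\delta$. So if $p = 3^k$, $k \geq 1$,
and $M_{p/q}$ is hyperbolic, then $\pi_1(M_{p/q})$ acts faithfully on the circle
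if and only if $|p-2q| \neq 1$.

We make no claim about circle actions when $p$ is not a power of $3$. In that
case there are cyclic quotients in which $\chi(\alpha) \neq 0$ and $\chi(\tau)$
is nonzero of order prime to $3$. Then $\tau$ has three orbits on the set of lines
and preserves no line, so lemma \ref{nested} fails. It would be interesting to
know whether the corresponding covers have left orderable groups.

Ba and Clay \cite{Ba-Cl} have proposed a version of the L-space conjecture for
circular orders. Together with the Main Theorem it predicts that every finite
cyclic cover of our hyperbolic examples is an L-space and has no coorientable taut
foliation. These manifolds give an explicit infinite family on which to test it.

Finally, the examples here are fillings of one cusped manifold. Are there closed
hyperbolic $3$-manifolds of arbitrarily large volume whose groups have no faithful
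action on the circle?

\end{document}
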